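\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}
\newcommand{\ii}{\mathrm i}\newcommand{\dd}{\mathrm d}\newcommand{\e}{\mathrm e}
\newcommand{\bH}{\mathbf H}\newcommand{\bw}{\mathbf w}
\newcommand{\fs}{\mathfrak s}\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\Tr}{Tr}

\title{Universality at all spectral singularities and classification of edge laws for Wigner matrices with arbitrary potential}
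\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $H=V+W$, where $W$ is a real symmetric or complex Hermitian Wigner matrix and $V$ is an arbitrary real diagonal matrix. We prove that, outside the bulk regime and on every scale $o(N^{-1/2})$, the local eigenvalue statistics depend only on the symmetry class and on the local scaling limit of the function that defines the deformed semicircle law. We assume no stability bound and no limiting distribution for $V$. On these scales we classify the limit laws of the largest eigenvalues, and we show that Airy statistics hold if and only if $V$ satisfies a condition of Lindeberg type. We also obtain cusp universality under such a condition, and the edge statistics for random potentials at the critical coupling.
\end{abstract}

\section{Introduction}

The local eigenvalue statistics of a large Wigner matrix $W$ are universal: they follow the sine process in the bulk and the Airy process at the edge. A diagonal matrix $V$ can have any statistics at all. Their sum
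\begin{equation}\label{model}
H=V+W
\end{equation}
is the mean-field model of a particle in a potential. Its eigenvalue density is the deformed semicircle law of Pastur \cite{Pa}.

Lee and Schnelli \cite{LS1} proved a local version of this law for random potentials. Their key hypothesis is a \emph{stability bound}: the subordination function $\omega(z)$ stays at a distance of order one from the entries of $V$. Under hypotheses of this kind the picture is well understood. The only singularities of the density are square root edges and cubic root cusps \cite{AEK}. Universality is known in the bulk \cite{LSSY}, at the edges \cite{Sh,CP,LS3,KY2,LY,AEKS} and at the cusps \cite{EKS,CEKS}.

Without the stability bound other statistics appear. Finitely many large entries of $V$ produce the Baik--Ben Arous--P\'ech\'e transition \cite{BBP,Pe,BV,KY1} and non-universal outliers \cite{CDF}. Random potentials produce Gaussian and Weibull laws \cite{J,LS2}. In determinantal models, further families of limits have been computed from contour integrals, some with infinitely many parameters \cite{BP,Di,NV}. Each of these results concerns a particular class of potentials. A local law that is uniform in the deformation was proved recently in \cite{CEH}. It leaves open the question of which local statistics \eqref{model} can have, and whether they are universal.

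In this paper we answer this question outside the bulk regime, for arbitrary $V$ and both symmetry classes. We attach to a spectral window a deterministic meromorphic function $\phi_N$, the \emph{local curve}. Our main result, Theorem~\ref{main}, states that if $\phi_N$ converges, then so do the local statistics, and the limit depends only on the limiting curve. The Airy and Pearcey processes correspond to the curves $u^2$ and $tu-u^3$. For non-Gaussian entries we need the window to have width $o(N^{-1/2})$. This restriction cannot be removed \cite{CDF}.

For the largest eigenvalues the outcome resembles the classical limit theory of sums of independent variables. The entries of $V$ receive weights $\theta_1^3\ge\theta_2^3\ge\dots$ of total mass one. The limit laws are indexed by the limits of these weights (Theorem~\ref{top}). The Airy process appears exactly when each weight is negligible (Theorem~\ref{LF}).

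The proof is a Lindeberg replacement of whole rows. It needs no local law for non-Gaussian matrices and no relaxation estimate for Dyson Brownian motion. Several ingredients have antecedents. Lindeberg's method was brought to random matrices in \cite{Ch,TV}, and its version for multilinear forms is in \cite{MOO}. A Gaussian flow with tuned edge parameters is used in \cite{LS3}. That adding rows and running Dyson Brownian motion have the same edge scaling limit is known, see \cite{So}. The microscopic Stieltjes transform is the central object in \cite{HZ,BH}. Lemma~\ref{weak} uses the method of characteristics of \cite{HL,SW}, and Lemma~\ref{slepian} is a variant of the Gaussian comparison in \cite{DS}.

The paper is organized as follows. In Section~2 we define the model, state the results and outline the proofs. In Section~3 we study the effect of adding one row. In Section~4 we prove convergence for Gaussian entries, and in Section~5 we pass to general entries. Section~6 treats the largest eigenvalues. The deterministic facts about local curves are proved in the Appendix.

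\section{Definition and Results}

\subsection{Free convolution and local curves}

Let $V=\mathrm{diag}(v_1,\dots,v_N)$ be real and deterministic. It may depend on $N$ in any way. Random potentials are treated by conditioning. Set
\[
z_N(\omega):=\omega+\frac1N\sum_{i=1}^N\frac1{\omega-v_i}\,.
\]
Let $m_{fc}$ be the Stieltjes transform of the free convolution of the semicircle law with the empirical law of $(v_i)$. The Pastur relation says that $\omega(z):=z+m_{fc}(z)$ is the solution in $\C^+$ of $z_N(\omega)=z$.

\begin{definition}
A \emph{frame} consists of real numbers $E_N,\xi_N$ and a scale $\eta_N>0$. Its \emph{local curve} is
\[
\phi_N(u):=\frac1{\eta_N}\Big[z_N\Big(\xi_N+\frac u{N\eta_N}\Big)-E_N\Big]\,.
\]
We say that $\phi_N$ \emph{converges to} $\phi$ if the convergence is locally uniform on $\C^+$ and $\im\phi(u_0)>0$ for some $u_0\in\C^+$.
\end{definition}

Every such limit is meromorphic on $\C$, with real poles and positive integer residues; see Lemma~\ref{curves}.

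\subsection{Assumptions}

\begin{definition}\label{wigner}
The matrix $W$ is real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$). Its entries are centered and independent up to symmetry, and $\E|\sqrt N w_{ij}|^p\le C_p$ for every $p$. For $i\ne j$ we assume $\E|w_{ij}|^2=1/N$, and also $\E w_{ij}^2=0$ if $\beta=2$. We call $W$ \emph{Gaussian} if it is the GOE or GUE, with diagonal variance $2/(\beta N)$.
\end{definition}

We denote the eigenvalues of $H$ by $\mu_1\ge\dots\ge\mu_N$. Point processes converge in the vague topology. If a point process has fewer than $k$ points, its $k$-th largest point is $-\infty$ by convention. The \emph{Airy$_\beta$ process} is the limit of $(N^{2/3}(\mu_k-2))_k$ for $V=0$ and Gaussian $W$.

\subsection{Results}

\subsubsection{Local statistics}

\begin{theorem}[Universality]\label{main}
Suppose that $\phi_N$ converges to $\phi$. Assume that $N\eta_N^2\to0$, or that $W$ is Gaussian. Then
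\[
\sum_k\delta_{(\mu_k-E_N)/\eta_N}
\]
converges in distribution to a point process $\Pi_\beta(\phi)$ whose law depends only on $\beta$ and $\phi$.

If in addition $N\eta_N(\max_iv_i-\xi_N)$ is bounded above, then for each $k$ the vector $((\mu_j-E_N)/\eta_N)_{j\le k}$ converges in distribution to the $k$ largest points of $\Pi_\beta(\phi)$.
\end{theorem}

A limit can be identified from any one example. Thus $\Pi_\beta(u^2)$ is the Airy$_\beta$ process. The curve $u^2+\sum_{i\le k}(u-a_i)^{-1}$ gives the critically spiked process of \cite{Pe,BV}. The curve $u+k/u$ gives the spectrum of a $k\times k$ GOE or GUE matrix.

The next statement describes the energies to which Theorem~\ref{main} applies. Given $E$, let $\eta$ be the unique solution of $N\eta\im\omega(E+\ii\eta)=1$. Then $\eta\le N^{-1/2}$. Put
\[
\xi:=\re\omega(E+\ii\eta)\,,\qquad
\mathfrak g(E):=\frac{\im\omega(E+\ii\eta)}{\eta\,|\omega'(E+\ii\eta)|}\,.
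\]

\begin{corollary}\label{scope}
Let $V$ and $E_N$ be arbitrary sequences such that $\mathfrak g(E_N)$ is bounded. Then every subsequence has a further subsequence along which the local curve of this frame converges.
\end{corollary}

\begin{remark}
At a distance $\kappa\gg N^{-2/3}$ inside a regular edge, $\mathfrak g$ is of order $N\kappa^{3/2}$, the number of eigenvalues between $E$ and the edge. We call $\mathfrak g\to\infty$ the bulk regime. One expects the sine process there, and we do not treat it. All other energies are covered by Corollary~\ref{scope}.
\end{remark}

\subsubsection{Largest eigenvalues}

Order the potential so that $v_1\ge\dots\ge v_N$. Let $\xi_N>v_1$ be the solution of $N^{-1}\sum_i(\xi_N-v_i)^{-2}=1$, and set
\begin{equation}\label{edgeframe}
E_N:=z_N(\xi_N)\,,\qquad \gamma_N^3:=\frac1N\sum_i\frac1{(\xi_N-v_i)^3}\,,\qquad \theta_i^{(N)}:=\frac1{\gamma_NN^{1/3}(\xi_N-v_i)}\,.
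\end{equation}
Then $\sum_i(\theta_i^{(N)})^3=1$, and $1\le\gamma_N\le N^{1/6}$ for every potential. For a sequence $\theta_1\ge\theta_2\ge\dots\ge0$ with $\sum\theta_i^3\le1$ we define
\[
\phi_\theta(u):=\Big(1-\sum_i\theta_i^3\Big)u^2+\sum_i\frac{\theta_i^3u^2}{1+\theta_iu}\,.
\]

\begin{theorem}[Classification of edge laws]\label{top}
Assume that $\gamma_N=o(N^{1/6})$, or that $W$ is Gaussian. Suppose that $\theta_i^{(N)}\to\theta_i$ for each $i$, which always holds along a subsequence. Then, for each $k$,
\begin{equation}\label{rescaled}
\big(\gamma_N^{-1}N^{2/3}(\mu_j-E_N)\big)_{j\le k}
\end{equation}
converges in distribution to the $k$ largest points of $\Pi_\beta(\phi_\theta)$. The largest point is almost surely finite. Every sequence $\theta$ as above occurs.
\end{theorem}

\begin{theorem}[Criterion for Airy statistics]\label{LF}
If
\begin{equation}\label{lind}
\frac{\max_i(\xi_N-v_i)^{-3}}{\sum_i(\xi_N-v_i)^{-3}}\longrightarrow0\,,
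\end{equation}
then for every $k$ the vector \eqref{rescaled} converges to the $k$ largest points of the Airy$_\beta$ process. Conversely, assume that $\gamma_N=o(N^{1/6})$ or that $W$ is Gaussian. If this convergence holds for every $k$, then \eqref{lind} holds.
\end{theorem}

\begin{remark}
No rate is needed in \eqref{lind}. Since $\gamma_N\ge1$, it holds whenever $\xi_N-v_1\gg N^{-1/3}$, whereas the stability bound asks for $\xi_N-v_1\ge c$. For Gaussian $W$, rotation invariance extends all our results to arbitrary Hermitian $V$.
\end{remark}

\subsubsection{Cusps}

\begin{corollary}\label{cusp}
Let $\xi_N\in\R\setminus\{v_i\}$ and $q_i:=(v_i-\xi_N)^{-1}$. Put $E_N:=z_N(\xi_N)$, and define $\eta_N$ by $(N\eta_N)^4=\sum_iq_i^4$. Suppose that
\[
\frac{\max_iq_i^4}{\sum_iq_i^4}\to0\,,\qquad\frac{\sum_iq_i^3}{(N\eta_N)^3}\to0\,,\qquad\frac{N-\sum_iq_i^2}{(N\eta_N)^2}\to t\in\R\,.
\]
Then the local statistics converge to $\Pi_\beta(tu-u^3)$.
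\end{corollary}

Taking a potential with two values identifies this limit, up to normalization, as the Pearcey process \cite{TW} for $\beta=2$ and as its real analogue \cite{CEKS} for $\beta=1$.

\subsubsection{Random potentials at the critical coupling}

Let $v_i=\lambda t_i$, where the $t_i$ are i.i.d.\ on $[-1,1]$ and independent of $W$. Suppose that their density is $(C_0+o(1))(1-t)^b$ as $t\uparrow1$, with $C_0>0$ and $b>1$. This includes the Jacobi measures of \cite{LS1}. Put $\lambda_+^2:=\E(1-t_1)^{-2}$. The cases $\lambda>\lambda_+$ and $\lambda<\lambda_+$ are studied in \cite{LS2}.

\begin{corollary}\label{critical}
Let $\lambda=\lambda_+$.
\begin{itemize}
\item[i.] If $b>2$, then \eqref{rescaled}, with the random parameters \eqref{edgeframe}, has the Airy$_\beta$ limit.
\item[ii.] Let $1<b<2$. Let $(a_i)$ be a Poisson process on $(-\infty,0)$ with intensity $C_0\lambda^{-b-1}|a|^b\,\dd a$, and let $S$ be the compensated sum of the $a_i^{-2}$. Then $(N^{b/(b+1)}(\mu_j-z_N(\lambda)))_{j\le k}$ converges to the $k$ largest points of $\Pi_\beta(\phi)$ with the random curve
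\[
\phi(u)=-Su+\sum_i\frac{u^2}{a_i^2(u-a_i)}\,.
\]
\end{itemize}
\end{corollary}

\subsection{Outline of proofs}

We follow the rescaled Stieltjes transform $s(\zeta)$, a random analytic function on $\C^+$. Deleting a row changes $s(\zeta)$ by at most $1/\im\zeta$. Hence a test function with bounded support in $s$ only sees minors for which $s$ is bounded as well. This observation takes the place of a local law.

Each row carries a parameter $\alpha$, and its effect can be expanded in powers of $\alpha$. For Gaussian entries, the first order term is a translation. The second order term is cancelled exactly by a change of the variance. What remains depends on the small rows only through $\sum\alpha^3$ and $\sum\alpha^4$, up to an error $\sum|\alpha|^5$. These two sums and the finitely many large rows can be read off from the curve. This reduces the Gaussian case to matrices of bounded dimension. For general entries, the same expansion reduces the comparison to low moments of quadratic forms.

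\section{Adding One Row}

\subsection{Preliminaries}

\subsubsection{Rescaling}

A \emph{system} is a triple $\fs=(c,\tau,A)$, where $c\in\R$, $\tau>0$, and $A=(a_1,\dots,a_n)$ is a list of real numbers, viewed as a diagonal matrix. Its matrix and its curve are
\[
\bH=c+\tau A+\sqrt\tau\,X\,,\qquad\phi_\fs(u)=c+\tau u+\sum_i\frac1{u-a_i}\,,
\]
where $X$ is $\sqrt n$ times a Wigner matrix. A frame defines the system $\fs_N$ with
\[
c=\frac{\xi_N-E_N}{\eta_N}\,,\qquad\tau=\frac1{N\eta_N^2}\,,\qquad a_i=N\eta_N(v_i-\xi_N)\,.
\]
For this system $\bH=(H-E_N)/\eta_N$ and $\phi_{\fs_N}=\phi_N$. Moving $\xi_N$ translates the variable $u$ and leaves $\bH$ unchanged. We may therefore assume that $0$ is not a pole of $\phi$.

Let $x_1\ge x_2\ge\dots$ be the eigenvalues of $\bH$, and let $G(\zeta)=(\bH-\zeta)^{-1}$. Using principal logarithms, set
\[
s(\zeta):=\frac{\zeta-c}\tau+\Tr G(\zeta)\,,\qquad
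\ell(\zeta):=\sum_k\log(\zeta-x_k)-\frac{(\zeta-c)^2}{2\tau}\,,
\]
so that $\ell'=-s$. We also set $Y:=\im\ell(\ii)-\pi\#\{i:a_i>0\}$. This variable is needed only to exclude outliers in Section~6.

\subsubsection{Test functions}

Fix points $\zeta_1,\dots,\zeta_m\in\C^+$, one of which is $\ii$. For $h$ analytic on $\C^+$, let $\cO[h]$ be the real vector formed by $\im h(\ii)$ and the derivatives $h^{(k)}(\zeta_j)$, $1\le k\le k_0$. The map $\cO$ is real linear and \emph{annihilates real constants}. We write $\cO[\ell]$ with the convention that its first coordinate is $Y$. Its other coordinates, denoted by $\mathbf s$, are values and derivatives of $-s$.

We need families of functions indexed by a parameter $R\ge2$. We write $a\prec b$, or $a=O_\prec(b)$, if $|a|\le C'R^Cb$, with $C$ and $C'$ independent of $R$, of the system and of the added row.

\begin{definition}
A \emph{test function} is a family $F=f(\cO[\ell])$, with $m$ and $k_0$ fixed and $f$ smooth, such that:
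\begin{itemize}
\item[i.] $|\zeta_j|$, $1/\im\zeta_j$ and $1/|\zeta_j-\zeta_l|$, for $j\ne l$, are $\prec1$;
\item[ii.] $f$ vanishes when $|s(\zeta_1)|>R^C$;
\item[iii.] $f$ and each of its derivatives is $\prec(1+|\mathbf s|)^C$.
\end{itemize}
A test function that does not depend on $R$ is called \emph{fixed}. For these we take $R=2$.
\end{definition}

A \emph{Herglotz function} is an analytic map $h:\C^+\to\C^+\cup\R$. It satisfies $|h'(\zeta)|\le\im h(\zeta)/\im\zeta$. By the Schwarz--Pick lemma and Cauchy's estimates,
\begin{equation}\label{harnack}
|h^{(k)}(\zeta_j)|\prec|h(\zeta_l)|\,,\qquad\im h(\zeta_j)\prec\im h(\zeta_l)\,.
\end{equation}
Since $s$ is Herglotz, $F\prec1$ for every test function.

Herglotz functions that are bounded at one point form a compact set for locally uniform convergence. Their convergence implies vague convergence of the representing measures. The representing measure of $s$ is $\sum_k\delta_{x_k}$. So convergence in distribution of $s$ implies convergence of the point process.

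\subsubsection{Schur complement formula}

Append a row with parameter $a$ to the system, keeping $c$ and $\tau$. Let $w_0$ be the new diagonal entry of $X$ and $\bw=(w_j)$ the rest of the new column. Let $\E_0$ be the expectation over these variables. Define the Herglotz function
\[
\Xi(\zeta):=\frac{\zeta-c}\tau+\bw^*G(\zeta)\bw-\frac{w_0}{\sqrt\tau}\,.
\]
Mark quantities of the enlarged system by $+$. The Schur complement formula gives
\begin{equation}\label{schur}
\ell^+=\ell+\log(\Xi-a)+\log\tau\,,\qquad s^+=s-\frac{\Xi'}{\Xi-a}\,,\qquad G^+_{00}=\frac1{\tau(a-\Xi)}\,.
\end{equation}
In particular, with $\alpha=1/a$,
\begin{equation}\label{interlace}
|s^+(\zeta)-s(\zeta)|\le\frac1{\im\zeta}\,,\qquad\cO[\ell^+]=\cO[\ell]+\cO[\log(1-\alpha\Xi)]\,.
\end{equation}
We have $\E_0\Xi=s$ and $\tau^{-1}+\Tr|G|^2=\im s/\im\zeta$. The standard moment bound for quadratic forms therefore gives
\begin{equation}\label{lde}
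\big(\E_0|\Xi(\zeta)-s(\zeta)|^p\big)^{1/p}\le C_p\Big(\frac{\im s(\zeta)}{\im\zeta}\Big)^{1/2}\,.
\end{equation}

\subsection{Expansion in the row parameter}

Let $Z$ be the real vector of the values $\Xi^{(k)}(\zeta_j)$, $0\le k\le k_0$. Let $P_k(Z)$ be the coefficient of $\alpha^k$ in the Taylor expansion of $f(\cO[\ell]+\cO[\log(1-\alpha\Xi)])$. It is a homogeneous polynomial of degree $k$ in $Z$, whose coefficients are linear combinations of derivatives of $f$ at $\cO[\ell]$. For example,
\begin{equation}\label{P2}
P_1=-f'\cdot\cO[\Xi]\,,\qquad P_2=-\tfrac12f'\cdot\cO[\Xi^2]+\tfrac12f''(\cO[\Xi],\cO[\Xi])\,.
\end{equation}

\begin{lemma}\label{taylor}
For every test function, every realization of $\bH$, and $0<|\alpha|\le1$,
\[
\E_0F(\bH^+)=\sum_{k=0}^4\alpha^k\,\E_0P_k(Z)+O_\prec(|\alpha|^5)\,.
\]
\end{lemma}

\begin{proof}
If $|s(\zeta_1)|>R^C+1/\im\zeta_1$, all terms vanish by \eqref{interlace}. Otherwise each moment of $Z$ is $\prec1$, by \eqref{harnack} and \eqref{lde}. On the event $|\alpha||Z|\le1/2$, Taylor's theorem gives a remainder $\prec|\alpha|^5(1+|Z|)^C$. The complementary event has probability $\prec|\alpha|^{10}$. Its contribution is bounded by the Cauchy--Schwarz inequality.
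\end{proof}

\subsection{A weak local law for Gaussian entries}

Put $\kappa:=2/\beta-1$.

\begin{lemma}\label{weak}
Fix $c_0>0$ and let $X$ be Gaussian. Let $\im u=R\ge2$, and suppose that $\zeta:=\phi_\fs(u)$ satisfies $\im\zeta\ge c_0R$. Then
\[
\P\big(|s(\zeta)-u|>1\big)\le C\,\frac{\log(2+\tau)}R\,,
\]
where $C$ depends only on $c_0$.
\end{lemma}

\begin{proof}
We may take $c=0$. Let $\bH_t=\tau A+B_t$, $0\le t\le\tau$, where $B$ is a matrix Brownian motion. Put $g_t(z)=\Tr(\bH_t-z)^{-1}$ and
\[
g_*:=g_0(\tau u)\,,\qquad z_t:=\tau u-tg_*\,,\qquad\Delta_t:=g_t(z_t)-g_*\,.
\]
Then $z_\tau=\zeta$, $\Delta_0=0$ and $\Delta_\tau=s(\zeta)-u$. Write $y_t=\im z_t$ and $y=y_\tau$. We have $0\le\im g_*\le R$ and $y_t\ge\max\{y,(\tau-t)R\}$. It\^o's formula gives
\[
\dd\Delta_t=\Big(\Delta_tg_t'+\frac\kappa2g_t''\Big)\dd t+\dd M_t\,,
\]
where $g_t$ and its derivatives are evaluated at $z_t$. Here $|g_t'|\le\im g_t/y_t$, $|g_t''|\le2\im g_t/y_t^2$, and $\dd\langle M,\overline M\rangle\le2\im g_t\,y_t^{-3}\dd t$.

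Stop the process $\Theta_t:=y_t\Delta_t$ when $|\Theta_t|$ reaches $y$. Before that time $|\Delta_t|\le1$ and $\im g_t\le\im g_*+|\Delta_t|\le2R$. Since $\dot y_t=-\im g_*$, the drift of $|\Theta_t|^2$ is at most
\[
\frac{2|\Theta_t|^2|\Delta_t|}{y_t}+\frac{4R(|\Theta_t|+1)}{y_t}\le\frac{2y^3}{y_t^2}+\frac{4R(y+1)}{y_t}\,.
\]
Moreover $\int_0^\tau y_t^{-2}\dd t\le2/(Ry)$ and $\int_0^\tau Ry_t^{-1}\dd t\le C\log(2+\tau)$. So the stopped process has second moment at most $Cy^2/R+Cy\log(2+\tau)$. Markov's inequality completes the proof.
\end{proof}

\section{Convergence for Gaussian Entries}

In this section $X$ is Gaussian, and $\Phi_\fs(F):=\E F(\bH)$.

\subsection{Adding a row and changing the variance}

\begin{lemma}\label{generators}
There are linear maps $L_2,L_3,L_4$ on test functions, depending only on $\beta$, with the following property. For every system $\fs=(c,\tau,A)$ and $0<|\alpha|\le1$,
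\begin{align}
\Phi_{(c+\alpha,\,\tau,\,A\cup\{1/\alpha\})}(F)&=\Phi_\fs\big(F+\alpha^2L_2F+\alpha^3L_3F+\alpha^4L_4F\big)+O_\prec(|\alpha|^5)\,,\label{row}\\
\partial_\tau\Phi_\fs(F)&=-\Phi_\fs(L_2F)\,.\label{heat}
\end{align}
\end{lemma}

\begin{proof}
Extend $s$ and $\Xi$ to the lower half plane by reflection. For $k\ge2$, the joint cumulants of the Gaussian quadratic forms $\Xi$ under $\E_0$ are divided differences of $s$:
\begin{equation}\label{cumulants}
\mathrm{cum}\big(\Xi(z_1),\dots,\Xi(z_k)\big)=(k-1)!\,(2/\beta)^{k-1}s[z_1,\dots,z_k]\,.
\end{equation}
Indeed, $\Tr G(z_1)\cdots G(z_k)$ is the divided difference of $\Tr G$. For $k=2$ the variance of $w_0/\sqrt\tau$ supplies the remaining term $2/(\beta\tau)$. It follows that $\E_0P_k(Z)$ is a test function, with a larger $k_0$, which does not depend on the system.

Next, $\partial_c\ell=s$. So $\partial_c\Phi_\fs(F)=\Phi_\fs(TF)$, where $TF:=f'\cdot\cO[s]$ is again a test function. We expand in $c$ to fourth order and apply Lemma~\ref{taylor} to each term. This gives an expansion as in \eqref{row}, with a linear term that we still have to compute.

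Up to a constant, the increment of $\ell$ is
\[
\ell(\zeta-\alpha)-\ell(\zeta)+\log\big(1-\alpha\Xi(\zeta-\alpha)\big)
=-\alpha(\Xi-s)+\alpha^2\Big(\Xi'-\frac{s'}2-\frac{\Xi^2}2\Big)+\cdots.
\]
The linear term has mean zero. By \eqref{cumulants}, $\E_0\Xi^2=s^2+(2/\beta)s'$. Therefore
\begin{equation}\label{L2}
L_2F=-\tfrac12f'\cdot\cO[s^2+\kappa s']+\tfrac12\E_0f''\big(\cO[\Xi-s],\cO[\Xi-s]\big)\,.
\end{equation}

To prove \eqref{heat} we may take $c=0$. We have
\[
\partial_\tau\bH=A+\frac X{2\sqrt\tau}=\frac{\bH}\tau-\frac X{2\sqrt\tau}\,.
\]
Let $D$ denote the derivative in $\bH$, and let $X'$ be an independent copy of $X$. Gaussian integration by parts gives
\[
\partial_\tau\E F=\E\Big[\partial_\tau F+\frac1\tau DF(\bH)-\frac12D^2F(X',X')\Big]\,,
\]
where $\partial_\tau F$ is taken at fixed $\bH$. Write $g=\Tr G$. Then
\[
\partial_\tau\ell=\frac{\zeta^2}{2\tau^2}\,,\qquad D\ell(\bH)=n+\zeta g\,,\qquad\E_{X'}D^2\ell(X',X')=-g^2-\kappa g'\,.
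\]
The terms containing $f'$ thus add up to $\frac12f'\cdot\cO[s^2+\kappa s']$, since $\cO$ annihilates real constants. The term containing $f''$ is $-\frac12f''$ contracted with the covariance of $\cO[\Tr GX']$. The covariance of $\Tr G(z_1)X'$ and $\Tr G(z_2)X'$ is $(2/\beta)\Tr G(z_1)G(z_2)$. This is also the covariance of $\Xi+w_0/\sqrt\tau$, and $\cO$ annihilates $w_0$. Comparing with \eqref{L2} gives \eqref{heat}.
\end{proof}

For $0<|\alpha|\le1$ we define the \emph{compensated step}
\[
\fs\circ\alpha:=\big(c+\alpha,\ \tau+\alpha^2,\ A\cup\{1/\alpha\}\big)\,.
\]
It changes the curve by
\begin{equation}\label{curvestep}
\phi_{\fs\circ\alpha}(u)-\phi_\fs(u)=-\frac{\alpha^3u^2}{1-\alpha u}=-\alpha^3u^2-\alpha^4u^3-\frac{\alpha^5u^4}{1-\alpha u}\,.
\end{equation}
Expand in $\tau$ to second order by \eqref{heat}, and then apply \eqref{row}. The terms of order $\alpha^2$ cancel. With $M_3=L_3$ and $M_4=L_4-L_2^2/2$ we obtain
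\begin{equation}\label{step}
\Phi_{\fs\circ\alpha}(F)=\Phi_\fs(F)+\alpha^3\Phi_\fs(M_3F)+\alpha^4\Phi_\fs(M_4F)+O_\prec(|\alpha|^5)\,.
\end{equation}

\subsection{Comparison of potentials}

Compensated steps commute. For a finite list $\cA\subset[-1,1]\setminus\{0\}$, let $\fs\circ\cA$ be the result of all its steps, and put $p_k(\cA):=\sum_{\alpha\in\cA}\alpha^k$. We also apply this notation to triples whose second entry is not positive.

\begin{proposition}\label{compare}
Let $\fs_0=(c_0,\tau_0,A_0)$ with $\tau_0\in\R$. If $\fs_0\circ\cA$ and $\fs_0\circ\cB$ are systems, then
\[
\Phi_{\fs_0\circ\cA}(F)-\Phi_{\fs_0\circ\cB}(F)\prec|p_3(\cA)-p_3(\cB)|+|p_4(\cA)-p_4(\cB)|+\sum_{\alpha\in\cA\cup\cB}|\alpha|^5\,.
\]
\end{proposition}

\begin{proof}
Apply to both systems $n$ further steps with $\alpha^2=(|\tau_0|+1)/n$. By \eqref{step}, this changes the expectations by $O_\prec(n|\alpha|^3)$, which tends to zero as $n\to\infty$. We may therefore assume $\tau_0>0$.

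Starting from $\fs_0$, perform each step of $\cA$ with probability $t$ and each step of $\cB$ with probability $1-t$, all independently. Let $\Phi^t$ be the resulting averaged expectation. Let $\Phi^{t,\alpha}$ be the same with the step $\alpha$ omitted. By \eqref{step},
\[
\partial_t\Phi^t(F)=\sum_{\alpha\in\cA\cup\cB}\pm\Big(\alpha^3\Phi^{t,\alpha}(M_3F)+\alpha^4\Phi^{t,\alpha}(M_4F)+O_\prec(|\alpha|^5)\Big)\,,
\]
with the sign $+$ on $\cA$ and $-$ on $\cB$. Applying \eqref{step} to $M_kF$ gives $\Phi^{t,\alpha}(M_kF)=\Phi^t(M_kF)+O_\prec(|\alpha|^3)$. Since $\Phi^t(M_kF)\prec1$, integration over $t$ proves the claim.
\end{proof}

\subsection{Existence of the limit}

Fix a smooth function $\chi:\C\to[0,1]$ with $\chi(z)=1$ for $|z|\le2$ and $\chi(z)=0$ for $|z|\ge3$.

\begin{proposition}\label{gauss}
Let $\fs_N$ be any sequence of Gaussian systems whose curves converge to $\phi$. Then $\Phi_{\fs_N}(F)$ converges for each fixed test function. The functions $s$ converge in distribution to a random Herglotz function $s_\phi$. Both limits depend only on $\beta$ and $\phi$. Moreover, if $\im u=R\ge2$, $|u|\le2R$ and $\im\phi(u)\ge c_0R$, then
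\begin{equation}\label{limitlaw}
\P\big(|s_\phi(\phi(u))-u|>3\big)\le C\,\frac{\log R}R\,.
\end{equation}
\end{proposition}

\begin{proof}
We use the decomposition $\fs_N=\fs_{0,N}\circ\cA_N$ and the list $\cB$ of Lemma~\ref{approx}, with a large cutoff $\Lambda$. For large $N$, the systems $\fs_{0,N}\circ\cB$ have fixed dimension, and their parameters converge to those of $\fs^\Lambda$. Proposition~\ref{compare} therefore gives
\begin{equation}\label{cauchy}
\limsup_{N\to\infty}\big|\Phi_{\fs_N}(F)-\Phi_{\fs^\Lambda}(F)\big|\prec\Lambda^{-1}\,.
\end{equation}
The system $\fs^\Lambda$ depends only on $\phi$ and $\Lambda$. Letting $\Lambda\to\infty$ proves the first claim.

Let $u$ be as in the statement. By Lemma~\ref{curves}, $F:=\chi(s(\phi(u))-u)$ is a test function with parameter $R$. Choose $\Lambda$ of order $R^{C_1}$. If $C_1$ is large, the right side of \eqref{cauchy} is $O(1/R)$, and also $\phi_{\fs^\Lambda}(u)=\phi(u)+O(1/R)$. The variance parameter of $\fs^\Lambda$ is at most $C\Lambda^7$. So Lemma~\ref{weak} and the bound $|s'|\le\im s/\im\zeta$ give $\Phi_{\fs^\Lambda}(F)\ge1-CR^{-1}\log R$. Hence
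\[
\lim_{N\to\infty}\Phi_{\fs_N}(F)\ge1-CR^{-1}\log R\,.
\]
By Lemma~\ref{curves}, the points $u=\re u_0+\ii R$ satisfy the hypotheses for all large $R$. So $s$ is tight. The fixed test functions determine its finite dimensional distributions. This proves the convergence, and \eqref{limitlaw} follows from the last display.
\end{proof}

We define $\Pi_\beta(\phi)$ to be the representing measure of $s_\phi$.

\section{Replacement of the Matrix Entries}

\begin{proposition}\label{replace}
Suppose that the curves of $\fs_N$ converge to $\phi$ and that $\tau\to\infty$. Let $X$ have general entries. Then $\E F(\bH)-\Phi_{\fs_N}(F)\to0$ for every fixed test function $F$ that depends only on $Y$ and the values $s(\zeta_j)$.
\end{proposition}

Propositions~\ref{gauss} and \ref{replace} prove the first part of Theorem~\ref{main}.

\subsection{A cutoff}

Put $\vartheta_j:=(1+|a_j|)^{-1}$. Lemma~\ref{curves} and the Cauchy--Schwarz inequality give
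\begin{equation}\label{sums}
\sum_j\vartheta_j^4\le C\,,\qquad\sum_j\vartheta_j^3\le C\tau^{1/2}\,,\qquad\sum_j\vartheta_j^2\le C\tau\,.
\end{equation}
For a small $\varepsilon>0$ we set
\[
R:=\tau^\varepsilon\,,\qquad u_*:=\re u_0+\ii R\,,\qquad\zeta_*:=\phi_N(u_*)\,,\qquad\widetilde F:=F\cdot\chi\big(s(\zeta_*)-u_*\big)\,.
\]
Then $\im\zeta_*\ge c_0R$ and $|\zeta_*|\le CR^4$. We add $\zeta_*$ to the test points. We will prove that
\begin{equation}\label{goal}
\E\widetilde F(\bH)-\Phi_{\fs_N}(\widetilde F)\prec\tau^{-1/10}\,,
\end{equation}
and the same with $F$ replaced by $1$. In this section the exponent $C$ in $\prec$ does not depend on $\varepsilon$, although $C'$ may. So the right side of \eqref{goal}, including the factor $R^C$, tends to zero for small $\varepsilon$.

For Gaussian entries, the factor $\chi$ tends to $1$ in probability by Lemma~\ref{weak}. By \eqref{goal} with $F=1$, it does so for general entries too. Thus \eqref{goal} implies Proposition~\ref{replace}.

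\subsection{A priori estimates}

Suppose that $|s(\zeta_*)-u_*|\le5$, and add a row with parameter $a$. By \eqref{lde}, all moments of $\Xi(\zeta_*)-u_*$ are bounded. Also $|u_*-a|\ge c(R+|a|)$ and $\im u_*=R$. Apply Markov's inequality at $\zeta_*$, and then \eqref{harnack} to $-1/(\Xi-a)$ and to $\Xi$. For every $D$ we obtain, at all test points,
\begin{align}
|\Xi(\zeta_l)-a|^{-1}&\prec(1+|a|)^{-1}&&\text{with probability at least }1-C_D(R+|a|)^{-D}\,,\label{good1}\\
(\im\Xi(\zeta_l))^{-1}&\prec1&&\text{with probability at least }1-C_DR^{-D}\,.\label{good2}
\end{align}
The exponents in $\prec$ do not depend on $D$.

Now let $\bH$ be the matrix of $\fs_N$ with one row deleted. Its entries may be any mixture of original and Gaussian ones. Define
\[
\Omega:=\{|s(\zeta_*)-u_*|\le4\}\,,\qquad d_j:=\max_l|G_{jj}(\zeta_l)|\,,\qquad r_j:=\max_l\im G_{jj}(\zeta_l)\,.
\]

\begin{lemma}\label{diag}
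We have
\[
\E\,\mathbf 1_\Omega\sum_jd_j^2\prec\tau^{-1}\,,\qquad\E\,\mathbf 1_\Omega\sum_jr_j^{3/2}\prec\tau^{-1}\,,\qquad\E\,\mathbf 1_\Omega\sum_jd_jr_j\prec\tau^{-3/2}\,.
\]
\end{lemma}

\begin{proof}
On $\Omega$, the minor with row $j$ also deleted satisfies $|s(\zeta_*)-u_*|\le5$, by \eqref{interlace}. Let $\Xi_j$ be the function associated with row $j$. By \eqref{schur},
\[
G_{jj}=\frac1{\tau(a_j-\Xi_j)}\,,\qquad\im G_{jj}=\frac{\im\Xi_j}{\tau|a_j-\Xi_j|^2}\,.
\]
We use \eqref{good1} and \eqref{lde}. On the exceptional event we use $|G_{jj}|\le1/\im\zeta_l$, and we choose $D$ large in terms of $\varepsilon$. This gives
\[
\|\mathbf 1_\Omega d_j\|_2\prec\vartheta_j/\tau\,,\qquad\|\mathbf 1_\Omega r_j\|_2\prec\vartheta_j^2/\tau\,.
\]
The claims now follow from \eqref{sums}.
\end{proof}

\subsection{Comparison of two rows}

Consider two distributions of the added row, both as in Definition~\ref{wigner}. For a function $P$ of $Z$, let $\delta(P)$ be the difference of the two values of $\E_0P(Z)$. Here $Z$ consists of the values of $\Xi$ and $\Xi'$, and $P$ may depend on the minor.

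\begin{lemma}\label{tworows}
The following estimates hold.
\begin{itemize}
\item[i.] If $P$ and its first three derivatives are $\prec(1+|Z|)^C$ on $\Omega$, then $\E\,\mathbf 1_\Omega|\delta(P)|\prec\tau^{-1/2}$.
\item[ii.] If in addition $P$ is a polynomial of degree at most three, then $\E\,\mathbf 1_\Omega|\delta(P)|\prec\tau^{-1}$.
\item[iii.] For the polynomials \eqref{P2} of $\widetilde F$, we have $\delta(P_1)=0$ and $\E\,\mathbf 1_\Omega|\delta(P_2)|\prec\tau^{-3/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
We work on $\Omega$. Up to a constant and the term $w_0/\sqrt\tau$, each coordinate of $Z$ is $\bw^*B\bw$, where $B$ is the real or imaginary part of $G(\zeta_l)$ or $G(\zeta_l)^2$. The Ward identity gives
\[
|B_{jj}|\prec d_j\,,\qquad\sum_k|B_{jk}|^2\prec r_j\,,\qquad\sum_jr_j\prec1\,.
\]
Write $Z=\E_0Z+Z^d+Z^o$. Here $Z^d$ contains the terms $B_{jj}(|w_j|^2-1)$ and $w_0/\sqrt\tau$, and $Z^o$ contains the off-diagonal terms. In each $L^p(\E_0)$ we have $Z^o\prec1$ and
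\[
Z^d\prec\sigma:=\Big(\tau^{-1}+\sum_jd_j^2\Big)^{1/2}\,.
\]

\emph{i.} Dropping $Z^d$ costs $O_\prec(\sigma)$. The vector $Z^o$ is real affine in each $w_j$, with a coefficient that is independent of $w_j$ and of size $\prec r_j^{1/2}$ in $L^p$. Replace the $w_j$ one at a time. Their first two moments agree, so Taylor's formula bounds the total change by $O_\prec(\sum_jr_j^{3/2})$. Now apply Lemma~\ref{diag}.

\emph{ii.} We compare the moments of order at most three. Those with two or more factors of $Z^d$ are $\prec\sigma^2$. Moments of type $Z^dZ^o$ vanish, and those of type $Z^oZ^o$ agree.

In a moment of type $Z^dZ^oZ^o$, the two off-diagonal terms must use the same pair of indices, and this pair must contain the diagonal index. Such a moment is therefore $\prec\sum_jd_jr_j$.

In a moment of type $Z^oZ^oZ^o$, the three pairs form a triangle or coincide. Triangles involve only second moments and so agree. The remaining terms are $\prec\max_B\sum_{j,k}|B_{jk}|^3\prec\sum_jr_j^{3/2}$. Lemma~\ref{diag} again gives the claim.

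\emph{iii.} The first claim follows from $\E_0\Xi=s$. In $\delta(P_2)$ only the moments of type $Z^dZ^d$ survive. The variable $w_0$ contributes nothing, because $\cO$ annihilates real constants. Hence
\[
\delta(P_2)\prec\sum_j\Big(\big|\cO[G_{jj}^2]\big|+\big|\cO[G_{jj}]\big|^2\Big)\,.
\]
The map $\cO$ takes an imaginary part or a derivative, and $|G_{jj}'|\le\im G_{jj}/\im\zeta$. So the right side is $\prec\sum_jd_jr_j$.
\end{proof}

\subsection{Proof of (\ref{goal})}

We make the rows of $X$ Gaussian one after the other. The $i$-th replacement changes only entries in row and column $i$. We condition on the minor without this row. By \eqref{interlace}, $\widetilde F$ vanishes unless the minor belongs to $\Omega$.

\emph{Case 1: $|a_i|\ge\tau^{1/10}$.} Put $\alpha=1/a_i$. By Lemmas~\ref{taylor} and \ref{tworows}, the change in $\E\widetilde F$ is
\[
\prec\alpha^2\tau^{-3/2}+|\alpha|^3\tau^{-1}+\alpha^4\tau^{-1/2}+|\alpha|^5\,.
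\]
By \eqref{sums}, the sum over these rows is $\prec\tau^{-1/10}$.

\emph{Case 2: $|a_i|<\tau^{1/10}$.} By \eqref{sums} there are at most $C\tau^{2/5}$ such rows. By \eqref{schur}, $\widetilde F$ is a function of $Z$. Multiply it by smooth cutoffs that restrict each $\im\Xi(\zeta_l)$ to be at least $R^{-C}$. If $C$ is large enough, \eqref{good2} shows that this changes the expectation by $O_\prec(R^{-D})$ for every $D$. The resulting function satisfies the hypothesis of Lemma~\ref{tworows}\,i. So each row contributes $O_\prec(\tau^{-1/2})$, and their sum is $\prec\tau^{-1/10}$.

This proves \eqref{goal}.\qed

\section{Largest Eigenvalues}

\subsection{An upper bound for Gaussian entries}

\begin{lemma}\label{slepian}
Let $X$ be Gaussian, $t>0$ and $u-2t/\beta>\max_ia_i$. Then
\[
\log\E\,\e^{tx_1}\le\frac\beta2\int_{u-2t/\beta}^u\phi_\fs(u')\,\dd u'\,.
\]
\end{lemma}

\begin{proof}
Let $h_0$ be a real Gaussian variable of variance $2/\beta$, independent of $X$. Let $h$ be a standard real ($\beta=1$) or complex ($\beta=2$) Gaussian vector with $\E|h_i|^2=1$. On the unit sphere, the processes $\langle e,Xe\rangle+h_0$ and $2\re\langle h,e\rangle$ have covariances
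\[
\frac2\beta\big(1+|\langle e,e'\rangle|^2\big)\ \ge\ \frac4\beta\re\langle e,e'\rangle\,,
\]
with equality for $e=e'$. By Slepian's lemma, $x_1+\sqrt\tau h_0$ is stochastically smaller than
\[
c+\max_{|e|=1}\big(\tau\langle e,Ae\rangle+2\sqrt\tau\re\langle h,e\rangle\big)\le c+\tau u+\sum_i\frac{|h_i|^2}{u-a_i}\,.
\]
Taking exponential moments gives
\[
\log\E\,\e^{tx_1}\le tc+t\tau u-\frac{t^2\tau}\beta-\frac\beta2\sum_i\log\Big(1-\frac{2t}{\beta(u-a_i)}\Big)\,.
\]
The right side equals the stated integral.
\end{proof}

\subsection{Proof of the second part of Theorem~\ref{main}}

The $a_i$ are now bounded above. Hence $\#\{i:a_i>0\}$ is eventually a constant $n_+$. For real $x$ outside the spectrum, $\im\ell(x)=\pi\#\{k:x_k>x\}$. Integrating along a segment gives
\begin{equation}\label{count}
\#\{k:x_k>x\}=n_++\frac1\pi\Big(Y-\im\int_\ii^xs(\zeta)\,\dd\zeta\Big)\,.
\end{equation}

First let $X$ be Gaussian. The functions $\phi_N$ are uniformly bounded on a real interval to the right of all the $a_i$. By Lemma~\ref{slepian}, $x_1$ is tight from above. Taking $x$ large in \eqref{count} shows that $Y$ is tight. By Proposition~\ref{gauss}, $(Y,s)$ converges in distribution. By Proposition~\ref{replace}, it has the same limit for general entries.

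Realize this convergence almost surely, and let $x$ be outside the limiting configuration. The measures are integer valued, so for large $N$ there is no eigenvalue near $x$. Then $s$ converges uniformly on the segment from $\ii$ to $x$, and the right side of \eqref{count} converges.

In the Gaussian case no eigenvalue escapes to $+\infty$. So the limit of \eqref{count} is the number of points of $\Pi_\beta(\phi)$ above $x$. This identity is a property of the limiting law of $(Y,s)$, and therefore it holds for general entries as well. Convergence of these counting functions is the claim.\qed

\subsection{Proof of Theorem~\ref{top}}

Use the frame \eqref{edgeframe} with $\eta_N=\gamma_NN^{-2/3}$. Then $a_i=-1/\theta_i^{(N)}$ and $\tau=\sum_i(\theta_i^{(N)})^2=N^{1/3}\gamma_N^{-2}$. By \eqref{curvestep},
\[
\phi_N(u)=u^2\int\frac{\nu_N(\dd\theta)}{1+\theta u}\,,\qquad\nu_N:=\sum_i(\theta_i^{(N)})^3\,\delta_{\theta_i^{(N)}}\,.
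\]
The probability measures $\nu_N$ on $[0,1]$ converge to $\nu:=\nu_0\delta_0+\sum_i\theta_i^3\delta_{\theta_i}$, where $\nu_0=1-\sum_i\theta_i^3$. So $\phi_N\to\phi_\theta$. For $u_R:=R(1+\ii)$ with $R\ge1$ we have
\begin{equation}\label{sector}
\frac\pi4\le\arg\phi_\theta(u_R)\le\frac\pi2\,,\qquad\im\phi_\theta(u_R)\ge R^2\int\frac{\nu(\dd\theta)}{1+\theta R}\ge\frac R2\,.
\end{equation}
Thus Theorem~\ref{main} applies.

Any $N$ positive numbers whose cubes sum to one arise as the $\theta_i^{(N)}$ of some potential. Given $\theta$, take the positive terms among $(1-1/n)\theta_1,\dots,(1-1/n)\theta_n$, and complete the list by equal numbers. If $n\to\infty$ slowly, then $\theta_i^{(N)}\to\theta_i$ and $\tau\to\infty$. So every $\theta$ occurs.

It remains to show that $\Pi_\beta(\phi_\theta)$ is almost surely not empty. If $\theta_1=0$, it is the Airy$_\beta$ process. Otherwise take Gaussian entries and delete the first row. The curves of the minors converge as well. By \eqref{limitlaw}, their limit $s^{(1)}$ satisfies $\im s^{(1)}(\ii)>0$ almost surely.

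Let $\Xi$ be the function associated with the first row. Given the minor, $\im\Xi(\ii)$ is a nonnegative constant plus a nonnegative Gaussian quadratic form. It is therefore below $\epsilon$ times its mean with probability $O(\sqrt\epsilon)$. Hence $\im\Xi(\ii)>0$ in any joint subsequential limit.

If the limiting configuration is empty, so is that of the minor, by interlacing. Then the limit of $\Xi$ has zero representing measure, so it is real affine with positive slope. Thus $\Xi-a_1$ has a real zero. By \eqref{schur}, $s$ has a pole there, which is a contradiction.\qed

\subsection{Proof of Theorem~\ref{LF}}

Condition \eqref{lind} says that $\theta_1^{(N)}\to0$. It implies $\tau\ge1/\theta_1^{(N)}\to\infty$ and $\phi_\theta(u)=u^2$. This is the limiting curve for $V=0$, so the first claim follows from Theorem~\ref{top}.

For the converse we show that $\Pi_\beta(\phi_\theta)$ is not the Airy$_\beta$ process when $\theta_1>0$. We use two known facts about the Airy$_\beta$ process \cite{RRV,Vi}. Its largest point exceeds $x$ with probability $\exp(-(2\beta/3+o(1))x^{3/2})$ as $x\to\infty$. Almost surely, the number of its points above $-x$ is $(2/(3\pi)+o(1))x^{3/2}$.

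\emph{Case 1: $\nu_0=0$ and $\sum_i\theta_i^2<\infty$.} Then $\phi_\theta(u)\le Cu$ for $u>0$. Lemma~\ref{slepian} with $u=2t/\beta$ and Fatou's lemma give $\log\E\,\e^{tx_1}\le Ct^2$ for the largest point $x_1$ of the limit. Its upper tail is thus sub-Gaussian, contrary to the first fact.

\emph{Case 2: $\nu_0>0$ or $\sum_i\theta_i^2=\infty$.} Put $\zeta_R:=\phi_\theta(u_R)$. By \eqref{sector}, $|\zeta_R|/R\to\infty$. Also $\zeta_R=(\nu_0+o(1))u_R^2$. Suppose the limit were the Airy$_\beta$ process. The second fact and the Herglotz representation would give, almost surely,
\[
s_{\phi_\theta}(\zeta_R)=b_1\zeta_R+(1+o(1))\sqrt{\zeta_R}\,,
\]
with a random $b_1\ge0$. By \eqref{limitlaw}, the left side is $u_R+O(1)$ with probability tending to one. This forces $b_1=0$ and then $\nu_0=1$, which contradicts $\theta_1>0$.\qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{scope}]
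In this frame $\phi_N(\ii)=\ii$ and $|\phi_N'(\ii)|=\mathfrak g(E_N)$. Apply Lemma~\ref{curves}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cusp}]
Put $\alpha_i=q_i/(N\eta_N)$. By \eqref{curvestep}, $\phi_N(u)\to tu-u^3$. Moreover $\tau=\sum_i\alpha_i^2+O(1)$, and $\sum_i\alpha_i^2\ge1/\max_i\alpha_i^2\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{critical}]
\emph{i.} Let $\varrho(\omega):=N^{-1}\sum_i(\omega-v_i)^{-2}$. This function is convex and decreasing for $\omega>\max v_i$. The variable $(1-t_1)^{-2}$ has finite moments of all orders $p<(b+1)/2$. Choose such a $p$ with $(b+1)/b<p<2$. The Marcinkiewicz--Zygmund law gives $\varrho(\lambda)=1+o(N^{-1/(b+1)})$ in probability.

On the other hand, $\lambda-\max v_i$ is of order $N^{-1/(b+1)}\gg N^{-1/3}$, and $|\varrho'(\lambda)|\ge2\varrho(\lambda)^{3/2}$. By convexity, $\varrho(\max v_i+MN^{-1/3})>1$ with probability tending to one, for each fixed $M$. So $N^{1/3}(\xi_N-\max v_i)\to\infty$, and \eqref{lind} holds in probability. Apply Theorem~\ref{LF} conditionally on $V$.

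\emph{ii.} Take $\xi_N=\lambda$, $E_N=z_N(\lambda)$ and $\eta_N=N^{-b/(b+1)}$. Then $\tau=N^{(b-1)/(b+1)}=\E\sum_ia_i^{-2}$, and
\[
\phi_N(u)=\Big(\tau-\sum_ia_i^{-2}\Big)u+\sum_i\frac{u^2}{a_i^2(u-a_i)}\,.
\]
The points $a_i$ converge to the stated Poisson process. As $N\to\infty$, the points with $|a_i|>\Lambda$ contribute $O(\Lambda^{b-3})$ to the variance of $\sum a_i^{-2}$, and $O(\Lambda^{b-2})$ to the mean of $\sum|a_i|^{-3}$. So $\phi_N\to\phi$ in distribution. In the limit $\sum_ia_i^{-2}=\infty$, and hence $\im\phi(\ii y)/y\to\infty$ as $y\to\infty$. Use a Skorokhod representation and apply Theorem~\ref{main} conditionally on $V$.
\end{proof}

\appendix
\section{Appendix: Local Curves}

\begin{lemma}\label{curves}
Let $\phi_N$ be the curves of systems $(c,\tau,A_N)$, and suppose that $\phi_N(\ii)$ and $\phi_N'(\ii)$ are bounded.
\begin{itemize}
\item[i.] We have $\sum_i(1+a_i^2)^{-2}\le C$, and $|\phi_N(u)|\le C|u|^4$ for $\im u\ge1$. The sequence $\phi_N$ is precompact on $\C^+$.
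\item[ii.] Suppose $\phi_N\to\phi$ on $\C^+$. Then $\phi$ is meromorphic on $\C$. The lists $A_N$ converge vaguely to its poles, counted with their residues. Away from the poles, $\phi_N\to\phi$ locally uniformly.
\item[iii.] If also $\im\phi(u_0)>0$, there is $c_0>0$ such that, for large $N$, $\sum_i(1+a_i^2)^{-1}\le C\tau$ and $\im\phi_N(\re u_0+\ii R)\ge c_0R$ for all $R\ge\im u_0$.
\end{itemize}
\end{lemma}

\begin{proof}
A direct computation gives
\[
\re\phi_N'(\ii)-\im\phi_N(\ii)=2\sum_i\frac1{(1+a_i^2)^2}\,,\qquad
\phi_N(u)=Q_N(u)+\sum_i\frac{(1+u^2)^2}{(1+a_i^2)^2(u-a_i)}\,,
\]
where $Q_N$ is a real polynomial of degree at most three. It has the same value and derivative as $\phi_N$ at $\ii$, so its coefficients are bounded. This proves \emph{i}.

The terms with $|a_i|>\Lambda$ contribute $O(1/\Lambda)$ on compact sets. So along any subsequence on which $Q_N$ and $A_N$ converge, $\phi_N$ converges to a meromorphic function with the stated poles. This function is determined by $\phi$, which proves \emph{ii}.

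Finally, $\im\phi_N(u)/\im u=\tau-\sum_i|u-a_i|^{-2}$, and the right side increases with $\im u$. This proves \emph{iii}.
\end{proof}

Let $\phi_N\to\phi$, and let $\Lambda$ be large and such that $\pm\Lambda$ are not poles. Put $\cA_N:=(1/a_i:|a_i|>\Lambda)$. There is a unique triple $\fs_{0,N}$ with $\fs_N=\fs_{0,N}\circ\cA_N$. Its list consists of the $a_i$ with $|a_i|\le\Lambda$.

\begin{lemma}\label{approx}
The triples $\fs_{0,N}$ converge to a triple $\fs_0$. There is a finite list $\cB$ such that
\[
\limsup_{N\to\infty}\Big(|p_3(\cA_N)-p_3(\cB)|+|p_4(\cA_N)-p_4(\cB)|+\sum_{\alpha\in\cA_N\cup\cB}|\alpha|^5\Big)\le\frac C\Lambda\,.
\]
The triple $\fs^\Lambda:=\fs_0\circ\cB$ depends only on $\phi$ and $\Lambda$. Its variance parameter lies in $(0,C\Lambda^7]$. For $u\in\C^+$ with $1\le|u|\le\Lambda/2$, we have $|\phi_{\fs^\Lambda}(u)-\phi(u)|\le C|u|^4/\Lambda$.
\end{lemma}

\begin{proof}
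Let $c_{0,N}$ and $\tau_{0,N}$ be the first two entries of $\fs_{0,N}$. By \eqref{curvestep},
\begin{equation}\label{split}
\phi_N(u)=c_{0,N}+\tau_{0,N}u-p_3(\cA_N)u^2-p_4(\cA_N)u^3+\sum_{|a_i|\le\Lambda}\frac1{u-a_i}-\sum_{\alpha\in\cA_N}\frac{\alpha^5u^4}{1-\alpha u}\,.
\end{equation}
On the disc $|u-2\ii|\le1$, both sums converge by Lemma~\ref{curves}, to limits determined by $\phi$. They are $O(\Lambda^3)$ and $O(1/\Lambda)$ respectively. So the four coefficients converge, to limits $c_0,\tau_0,p_3,p_4$ that are $O(\Lambda^3)$. Lemma~\ref{curves} also gives $0\le p_4\le C$ and $\sum_{\cA_N}|\alpha|^5\le C/\Lambda$.

Let $\cB$ consist of
\begin{itemize}
\item $\lfloor p_4\Lambda^4/2\rfloor$ copies of each of $\pm\Lambda^{-1}$;
\item $\lfloor|p_3|\Lambda^{12}\rfloor$ copies of $\operatorname{sign}(p_3)\Lambda^{-4}$;
\item $\lfloor\Lambda^{12}\rfloor$ copies of each of $\pm\Lambda^{-4}$.
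\end{itemize}
Then $p_k(\cB)=p_k+O(1/\Lambda)$ for $k=3,4$, and $\sum_\cB|\alpha|^5\le C/\Lambda$. Also $\Lambda^4\le p_2(\cB)\le C\Lambda^7$, so $\tau_0+p_2(\cB)>0$ for large $\Lambda$. The last claim follows by comparing \eqref{split} with the same formula for $\fs^\Lambda$.
\end{proof}

\end{document}
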